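\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cfb}{C_{\mathrm{FB}}}
\newcommand{\Cea}{C_{\mathrm{EA}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Additivity violation of feedback capacity]{Additivity violation of classical capacity \\ with classical feedback \\ via scrambling channels}
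\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{81P45, 94A40}
\keywords{quantum channels, classical feedback, additivity violation, entanglement-assisted capacity, random unitary matrices, relative entropy}

\begin{abstract}
We prove that the classical capacity of quantum channels assisted by classical feedback is not additive. Two channels whose feedback capacities are arbitrarily small can have an arbitrarily large feedback capacity when used together, even if one of them is a measurement. Moreover, a partner of arbitrarily small feedback capacity raises any given channel to its entanglement-assisted capacity. The examples apply a random Clifford unitary to $n$ qubits and output $m$ of them together with the name of the unitary. We show that their feedback capacity is $2m^2/(n+m)$ up to a factor $1+O(\log n/n)$, uniformly in $m$. The converse covers all adaptive codes with quantum memories. It rests on a trace inequality which compares the information gained in one channel use with the entanglement lost.
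\end{abstract}

\maketitle
\tableofcontents

\section{Motivation from feedback communication and our results}

Let $\Phi$ be a quantum channel from Alice to Bob. A \emph{feedback code} of length $L$ transmits a message $W$, uniformly distributed over $M$ values, in the following way \cite{BDSS,DQSW}. The two parties have quantum memories of arbitrary finite size, which start in a product state. Before each of the $L$ uses of $\Phi$, Bob applies an instrument with finitely many outcomes to everything he holds and tells Alice the outcome. Alice then produces the next input and her new memory by an operation depending on $W$ and on the feedback received so far. At the end, Bob measures his systems to guess $W$. The \emph{feedback capacity} $\Cfb(\Phi)$ is the supremum of the rates $(\log M)/L$ attainable with error probability tending to zero as $L\to\infty$. Throughout, $\log$ has base $2$. One has
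\begin{equation}\label{eq:chain}
C(\Phi)\le \Cfb(\Phi)\le \Cea(\Phi),
\end{equation}
where $C$ is the unassisted classical capacity and $\Cea$ is the entanglement-assisted one \cite{BSST,Bowen}.

Our subject is the question of additivity:
\begin{equation}\label{eq:question}
\Cfb(\Phi\otimes\Omega)\stackrel{?}{=}\Cfb(\Phi)+\Cfb(\Omega).
\end{equation}
Running two codes side by side gives the inequality $\ge$. Equality holds for classical channels, where feedback does not change the capacity \cite{Shannon}, and more generally for two entanglement-breaking channels \cite{BN,Shor}. If the feedback is allowed to be quantum, the capacity becomes $\Cea$ \cite{Bowen}, which is additive for all channels. On the other side, additivity fails for the quantum capacity \cite{SY}, the private capacity \cite{LWZG,SS} and the Holevo information \cite{Hastings}, in the last case even by unbounded amounts \cite{Wang}. To our knowledge, \eqref{eq:question} has remained undecided.

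The difficulty lies in bounding $\Cfb$ from above. Bennett, Devetak, Shor and Smolin \cite{BDSS} showed how feedback lets a noisy channel generate entanglement, which can then be spent to send messages through the same channel. In this way $\Cfb$ can exceed $C$ by any amount \cite{SS}. Ding, Quek, Shor and Wilde \cite{DQSW} bounded $\Cfb$ by the maximum average output entropy. Their proof follows the sum of Bob's information and the shared entanglement through a purified code. Further upper bounds were obtained by semidefinite programming in \cite{DKQSWW}, and recently by Wilde \cite{Wilde}, who uses entanglement of formation as a potential and arrives at a subadditive bound.

In this paper we study the following channels. Let $1\le m\le n$, and split a system $A$ of $n$ qubits as $A=C\otimes E$, where $C$ consists of $m$ qubits. A random unitary matrix $U$ on $A$ with finitely many values defines the \emph{scrambling channel}
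\begin{equation}\label{eq:channel}
\Phi(\rho)=\E\Big[\,|U\rangle\langle U|_Y\otimes \Tr_E(U\rho\, U^*)\Big].
\end{equation}
Here $Y$ is a classical register, called the label, which tells Bob the value of $U$. A fresh $U$ is drawn at each use. We write $\Phi_{n,m}$ when $U$ is uniform over the Clifford group modulo phases. This is the random encoding used by Hayden and Preskill \cite{HP}.

Our first result determines the feedback capacity of these channels asymptotically:
\begin{equation}\label{eq:intro-capacity}
\Cfb(\Phi_{n,m})=\Big(1+O\Big(\frac{\log n}{n}\Big)\Big)\frac{2m^2}{n+m},
\end{equation}
uniformly in $m$; see Theorem \ref{thm:capacity}. Thus the capacity tends to zero when $m=o(\sqrt n)$, although each use of the channel yields $m$ perfect ebits after one round of feedback. Up to the error term, no channel with $n$ input qubits which yields $m$ ebits can have a smaller feedback capacity.

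Our second result is the violation of additivity. For every channel $\Omega$ of input dimension at most $2^m$,
\begin{equation}\label{eq:intro-activation}
\lim_{n\to\infty}\Cfb(\Phi_{n,m})=0
\qquad\text{and}\qquad
\lim_{n\to\infty}\Cfb(\Phi_{n,m}\otimes\Omega)=\Cea(\Omega).
\end{equation}
Hence every channel for which the second inequality in \eqref{eq:chain} is strict violates \eqref{eq:question} with some partner (Theorem \ref{thm:violation}). The noiseless qubit channel is an example. Taking $\Omega$ to be another scrambling channel makes the right-hand side of \eqref{eq:question} arbitrarily small and the left-hand side arbitrarily large (Theorem \ref{thm:two-small}). A variant with short labels gives a violation proportional to the total number of output qubits (Theorem \ref{thm:short}).

The mechanism is as follows. A scrambling channel produces $m$ ebits per use, but it must destroy about $n/(2m)$ ebits for every bit it transmits. When $m\ll n$, its entanglement is therefore almost worthless to the channel itself, while a second channel can use it in full. The lower bounds follow the generate-and-spend scheme of \cite{BDSS}, and use the invariance of Bell states under conjugate pairs of unitaries, as in \cite{HW}. The upper bound uses the potential method of \cite{DQSW,Wilde}. Its new ingredient is Theorem \ref{thm:gain-loss}, which allows the entanglement to enter the potential with a weight of only about $2m/(n+m)$.

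Section \ref{sec:tools} proves this one-use inequality. Section \ref{sec:capacity} turns it into a bound for arbitrary feedback codes and establishes \eqref{eq:intro-capacity}. The violations are derived in Section \ref{sec:violation}, and Section \ref{sec:discussions} lists some remaining questions.

\section{Relative entropy and random unitary matrices}\label{sec:tools}

Decoupling theorems say that the output of \eqref{eq:channel} is nearly independent of a reference system unless the input is highly entangled with it. In a feedback code the reference is Bob's memory. Its size is unbounded, and the input may be highly entangled with it with small probability. We therefore need an estimate which is linear in the entanglement and does not involve the dimension of the reference.

\subsection{Entropies and entanglement-assisted codes}

All systems are finite-dimensional. We write $S$ for the von Neumann entropy, $S(\cdot|\cdot)$ for the conditional entropy and $I(\cdot:\cdot)$ for the mutual information. For positive semi-definite matrices, not necessarily of trace one, we set $D(\tau\|\omega)=\Tr[\tau(\log\tau-\log\omega)]$, with $D(0\|0)=0$. The positive and negative parts of a Hermitian matrix or a real number $X$ are denoted by $X_+$ and $X_-$, so that $X=X_+-X_-$. The Bell state in dimension $d$ is
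\[
|b_d\rangle=\frac1{\sqrt d}\sum_{j=1}^d|j\rangle\otimes|j\rangle ,
\]
and $|b_{2^m}\rangle$ is called $m$ ebits.

For a channel $\Omega$ from $A$ to $B$ and a pure state $\varphi$ on $RA$, put $\omega=(\id\otimes\Omega)(\varphi)$. We use the following two known facts.
\begin{enumerate}[label=\rm(F\arabic*)]
\item\label{F1} For every $\gamma>0$ there are codes for $L$ uses of $\Omega$ which consume at most $L(S(R)_\omega+\gamma)$ ebits and transmit at least $L(I(R:B)_\omega-\gamma)$ bits, with error tending to zero as $L\to\infty$. Moreover, $\Cea(\Omega)=\max_\varphi I(R:B)_\omega$. See \cite{BSST,DHW}.
\item\label{F2} If a state on $RB$ can be turned into $m$ ebits by local operations and classical communication, then $I(R:B)\ge 2m$. See \cite{CW}.
\end{enumerate}

\subsection{A trace inequality}

Relative entropies between linear combinations of two fixed matrices can be computed in a scalar model. The next lemma is a consequence of Frenkel's integral formula \cite{Frenkel}, and representations of this kind are developed in \cite{HT,LHC}. Appendix \ref{app:scalar} contains a proof.

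\begin{lemma}\label{lem:scalar}
Let $\sigma$ be an invertible state and let $0\le\tau\le K\sigma$. There is a probability measure $\nu$ on $[0,K]$ such that $\int u\,d\nu(u)=\Tr\tau$ and, for all $a>0$ and $b\ge0$,
\[
D(\tau\|a\sigma+b\tau)=\int u\log\frac{u}{a+bu}\,d\nu(u).
\]
\end{lemma}

The quantity $J$ below is bounded by R\'enyi divergences in \cite{CGHHL}. We need a bound by the relative entropy itself, with a coefficient that is small when $\Tr\tau$ is small.

\begin{proposition}\label{prop:trace}
Let $\sigma$ be an invertible state, $K>1$, $0\le \tau\le K\sigma$ and $p=\Tr\tau>0$. Put $c=1-1/K$ and
\[
J=\Tr\big[\tau\big(\log(\sigma+c\tau)-\log\sigma\big)\big].
\]
Then $J\le p\log K$. If in addition $p\le q<K/e$, then
\begin{equation}\label{eq:trace}
J\le \frac{\log K}{\log (K/(eq))}\,D(\tau\|p\sigma)+p\log(1+eq).
\end{equation}
\end{proposition}

\begin{proof}
Since $J=D(\tau\|\sigma)-D(\tau\|\sigma+c\tau)$, Lemma \ref{lem:scalar} gives
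\[
J=\int u\log(1+cu)\,d\nu(u).
\]
The first claim follows from $1+cu\le 1+cK=K$.

For the second claim, let $\alpha$ be the fraction in \eqref{eq:trace}. The function $x\mapsto\log(1+c2^x)$ is increasing and convex. Its value at $\log(eq)$ is at most $\log(1+eq)$, and its value at $\log K$ is $\log K$. We bound it by its chord between these two points, and by monotonicity to the left of them. This gives
\begin{equation}\label{eq:chord}
\log(1+cu)\le\log(1+eq)+\alpha\Big(\log\frac{u}{eq}\Big)_+ ,\qquad 0<u\le K.
\end{equation}
Next, the number $u\ln(u/p)-u+p$ is non-negative. It is also at least $u\ln(u/(eq))$, because $p\le q$. Hence
\begin{equation}\label{eq:plus}
u\Big(\log\frac{u}{eq}\Big)_+\le u\log\frac up+(p-u)\log e .
\end{equation}
The integral of the right-hand side of \eqref{eq:plus} against $\nu$ is $D(\tau\|p\sigma)$. Multiplying \eqref{eq:chord} by $u$ and integrating proves \eqref{eq:trace}.
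\end{proof}

\subsection{Information gain and entanglement loss}

From now on we write
\[
d=\dim A=2^n,\qquad k=\dim C=2^m,\qquad r=\dim E=2^{n-m},
\]
and we index the standard basis of $E$ by $i\in\F_2^{n-m}$. Let $\rho$ be a state on $AB$, where $B$ is an arbitrary system. For a unitary $U$ on $A$ define
\begin{equation}\label{eq:blocks}
\rho_i^U=\langle i|_E\, U\rho\, U^*\,|i\rangle_E,\qquad
\rho^U=\sum_i\rho_i^U,\qquad
p_i=\Tr\rho_i^U,\qquad
\sigma=\frac{I_C}{k}\otimes\rho_B .
\end{equation}
The matrices $\rho_i^U$, $\rho^U$ and $\sigma$ act on $CB$.

\begin{definition}\label{def:admissible}
For a random unitary $U$, the \emph{gain} and the \emph{loss} of $\rho$ are
\begin{align}
\mathcal G(\rho)&=\E\, D(\rho^U\|\sigma)=m-\E\, S(C|B)_{\rho^U},\label{eq:gain}\\
\mathcal L(\rho)&=\E\sum_i D(\rho_i^U\|p_i\sigma)=m+S(\rho_B)-\E\sum_i p_i\,S(\rho_i^U/p_i),\label{eq:loss}
\end{align}
where terms with $p_i=0$ are omitted. A pair $(\alpha,\eta)$ of non-negative numbers is \emph{admissible} for $U$ if
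\[
\mathcal G(\rho)\le\alpha\,\mathcal L(\rho)+\eta
\]
for every system $B$ and every state $\rho$ on $AB$.
\end{definition}

Convexity of the relative entropy gives $0\le\mathcal G\le\mathcal L$, so $(1,0)$ is always admissible. We now give conditions under which $\alpha$ can be much smaller.

For $w=(a,b)\in\F_2^{m}\times\F_2^m$ let $P_w=X^aZ^b$ be the corresponding Pauli matrix on $C$. Then $P_v^*P_w=\pm P_{v+w}$, and every matrix $\tau$ on $CB$ satisfies
\begin{equation}\label{eq:twirl}
\frac1{k^2}\sum_{w}P_w\tau P_w^*=\frac{I_C}{k}\otimes\Tr_C\tau .
\end{equation}
A random function $h\colon\F_2^{n-m}\to\F_2^{2m}$ is called \emph{$\delta$-universal} if
\[
\Pr[h(i)+h(j)=w]\le\frac{1+\delta}{k^2}\qquad\text{for all $i\ne j$ and all $w$}.
\]
It defines the controlled unitary $G_h=\sum_i P_{h(i)}\otimes|i\rangle\langle i|$ on $C\otimes E$.

\begin{theorem}[Gain versus loss]\label{thm:gain-loss}
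Let $\delta,\theta\ge0$ and $0<q<k^2/e$. Suppose that $U=G_hV$ up to a phase, where $V$ is a random unitary and $h$ is $\delta$-universal and independent of $V$. Suppose also that every state on $A$ satisfies
\begin{equation}\label{eq:flat}
\E\sum_{i:\,p_i>q}p_i\le\theta .
\end{equation}
Then the following pair is admissible for $U$:
\begin{equation}\label{eq:alpha-eta}
\alpha=\frac{2m}{\log(k^2/(eq))},\qquad
\eta=\log(1+\delta)+\log(1+eq)+2m\theta .
\end{equation}
\end{theorem}

\begin{proof}
Restricting $B$ to the support of $\rho_B$, we may assume that $\sigma$ is invertible. Fix the value of $V$ and put
\[
\tau_i=\rho_i^V,\qquad \sigma_i=\frac{I_C}k\otimes\Tr_C\tau_i,\qquad c=1-\frac1{k^2}.
\]
Then $\sum_i\sigma_i=\sigma$. Keeping only the term $w=0$ in \eqref{eq:twirl} shows that
\begin{equation}\label{eq:domination}
\tau_i\le k^2\sigma_i\le k^2\sigma .
\end{equation}
We have $\rho_i^U=P_{h(i)}\tau_iP_{h(i)}^*$, and the Pauli matrices commute with $\sigma$. Thus $p_i=\Tr\tau_i$ and $D(\rho_i^U\|p_i\sigma)=D(\tau_i\|p_i\sigma)$, and neither depends on $h$.

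First, we average over $h$ inside the logarithm, as is done for covering and decoupling in \cite{CGHHL,BCY}. For each $i$, universality together with \eqref{eq:twirl} and \eqref{eq:domination} gives
\begin{align*}
\E_h\big[P_{h(i)}^*\,\rho^U P_{h(i)}\big]
&=\tau_i+\sum_{j\ne i}\E_h\big[P_{h(i)+h(j)}\,\tau_j\,P_{h(i)+h(j)}^*\big]\\
&\le\tau_i+(1+\delta)(\sigma-\sigma_i)
\le(1+\delta)(\sigma+c\tau_i).
\end{align*}
The logarithm is operator concave and operator monotone. Hence, for $t>0$,
\begin{align*}
\E_h\Tr[\rho^U\log\rho^U]
&\le\sum_i\E_h\Tr\Big[\tau_i\log\big(P_{h(i)}^*\,\rho^UP_{h(i)}+tI\big)\Big]\\
&\le\sum_i\Tr\Big[\tau_i\log\big((1+\delta)(\sigma+c\tau_i)+tI\big)\Big].
\end{align*}
Let $t\to0$ and subtract $\Tr[\rho^U\log\sigma]=\sum_i\Tr[\tau_i\log\sigma]$. We obtain
\begin{equation}\label{eq:jensen}
\E_h D(\rho^U\|\sigma)\le\log(1+\delta)+\sum_i\Tr\big[\tau_i\big(\log(\sigma+c\tau_i)-\log\sigma\big)\big].
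\end{equation}

Second, \eqref{eq:domination} allows us to apply Proposition \ref{prop:trace} with $K=k^2$ to each non-zero term of \eqref{eq:jensen}. We use \eqref{eq:trace} if $p_i\le q$, and the bound $2mp_i$ otherwise. Since every $D(\tau_i\|p_i\sigma)$ is non-negative, this yields
\[
\E_h D(\rho^U\|\sigma)\le\alpha\sum_iD(\tau_i\|p_i\sigma)+\log(1+\delta)+\log(1+eq)+2m\sum_{i:\,p_i>q}p_i .
\]
Finally, average over $V$ and use \eqref{eq:flat}.
\end{proof}

The Clifford group is a unitary $2$-design \cite{DLT}, that is, the average of $U^{\otimes2}X(U^*)^{\otimes 2}$ over it equals the Haar average for every matrix $X$. This gives the following constants.

\begin{corollary}\label{cor:clifford}
Let $n\ge64$ and $n-m\ge5\log n$. Then
\[
\alpha=\frac{2m}{n+m-3\log n},\qquad\eta=\frac{8m}{n^2}
\]
is admissible for a uniformly random Clifford unitary.
\end{corollary}

\begin{proof}
Let $h$ be a uniformly random linear map. For $i\ne j$ the vector $h(i)+h(j)=h(i+j)$ is uniform, so $h$ is $0$-universal. The matrix $G_h$ is a product of controlled-$X$ and controlled-$Z$ gates, and hence a Clifford unitary. If $V$ is an independent uniform Clifford unitary, then $U=G_hV$ is uniform as well.

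For a pure state on $A$, the $2$-design property gives $\E\,p_i^2=k(k+1)/(d(d+1))$. By convexity, this is an upper bound for mixed states. Therefore
\[
\E\sum_{i:\,p_i>q}p_i\le\frac1q\,\E\sum_ip_i^2\le\frac{k+1}{q(d+1)}\le\frac{2}{qr}.
\]
Choose $q=n^2/r$, so that \eqref{eq:flat} holds with $\theta=2/n^2$. Our assumption gives $q\le n^{-3}$. In \eqref{eq:alpha-eta} we then have
\[
\log\frac{k^2}{eq}=n+m-\log(en^2)\ge n+m-3\log n,
\qquad
\log(1+eq)+2m\theta\le\frac4{n^3}+\frac{4m}{n^2}\le\frac{8m}{n^2}.
\]
Since $\mathcal L\ge0$, increasing $\alpha$ or $\eta$ preserves admissibility.
\end{proof}

\section{Feedback capacity of scrambling channels}\label{sec:capacity}

\subsection{Upper bound for all feedback codes}

An admissible pair controls codes of any length. We include a second channel in the statement for use in Section \ref{sec:violation}.

\begin{theorem}\label{thm:converse}
Let $\Phi$ be the scrambling channel \eqref{eq:channel}, and let $(\alpha,\eta)$ be admissible for its random unitary. Then
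\begin{equation}\label{eq:converse1}
\Cfb(\Phi)\le\alpha m+\eta .
\end{equation}
More generally, every channel $\Omega$ of output dimension $k'$ satisfies
\begin{equation}\label{eq:converse2}
\Cfb(\Phi\otimes\Omega)\le\Cea(\Omega)+\alpha(m+\log k')+\eta .
\end{equation}
\end{theorem}

\begin{proof}
The bound \eqref{eq:converse1} is the case of \eqref{eq:converse2} in which $\Omega$ has one-dimensional input and output. So fix a feedback code for $\Phi\otimes\Omega$ of length $L$, with $M$ messages and error probability $\epsilon$. We regard each channel use as a use of $\Phi$ followed by a use of $\Omega$.

First, we dilate the code without changing its statistics. Both parties purify their initial states locally. Alice's operations are replaced by isometries, and she keeps the additional systems. An instrument of Bob with Kraus operators $K_{f,j}$, where $f$ is the outcome, is replaced by the instrument with the single Kraus operator $\sum_jK_{f,j}\otimes|j\rangle\otimes|f\rangle$ for each $f$. He also keeps the additional systems. The environment of each use of $\Omega$ is counted on Alice's side. The system $E$ discarded in each use of $\Phi$ is measured in the standard basis, and the outcome $i$ is shown to neither party.

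At any moment, let $B$ denote everything on Bob's side. Let $T$ be the classical record consisting of $W$, all feedback so far, and the values of $U$ and $i$ from all earlier uses of $\Phi$. Given $T$, the joint state of the two sides is pure. Define
\[
\mathcal I=I(W:B),\qquad\mathcal S=S(B|T)\ge0 .
\]
Both quantities are zero at the start.

Second, we bound the change of $\mathcal I+\alpha\mathcal S$ in each kind of step.

\emph{Alice's operation.} The joint state of $T$ and $B$ is unchanged, and so are $\mathcal I$ and $\mathcal S$.

\emph{Bob's instrument and the feedback.} A channel which does not depend on $W$ is applied to $B$, so $\mathcal I$ does not increase. By purity, $\mathcal S$ equals the entropy of Alice's side given $T$. For each value of $T$, her state before the step is the average of her states conditioned on $f$. By concavity of the entropy, $\mathcal S$ does not increase when $f$ is added to the record.

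\emph{A use of $\Omega$.} Its output $B'$ joins $B$. Then $\mathcal S$ increases by at most $\log k'$, and $\mathcal I$ increases by
\[
I(W:B'|B)\le I(WB:B')\le\Cea(\Omega).
\]
The last inequality follows from \ref{F1} and data processing, because $WB$ can be obtained by a channel from a system purifying the input of $\Omega$.

\emph{A use of $\Phi$.} The systems $C$ and $Y$ join $B$. Here let $B$ and $T$ refer to the moment before the use, and let $\rho_t$ be the state of $AB$ given $T=t$. The label $Y$ is independent of the pair $(T,B)$. Therefore the increase of $\mathcal I$ is
\[
\Delta\mathcal I=I(W:C|BY)\le m-S(C|BYW)\le m-S(C|BYT)=\sum_t\Pr[T=t]\,\mathcal G(\rho_t).
\]
The second inequality is strong subadditivity, since $T$ contains $W$, and the last equality is \eqref{eq:gain}. The new record is $(t,U,i)$. Given this record, $Y$ is in a pure state and $CB$ is in the state $(\rho_t)_i^U/p_i$. Hence \eqref{eq:loss} gives
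\[
\Delta\mathcal S=m-\sum_t\Pr[T=t]\,\mathcal L(\rho_t).
\]
Admissibility now shows that $\Delta\mathcal I+\alpha\,\Delta\mathcal S\le\alpha m+\eta$.

Finally, let $\Gamma$ be the right-hand side of \eqref{eq:converse2}. Adding up all steps, we have $\mathcal I\le\mathcal I+\alpha\mathcal S\le L\Gamma$ just before Bob's last measurement. Holevo's bound and Fano's inequality give $(1-\epsilon)\log M\le L\Gamma+1$. Letting $L\to\infty$ and $\epsilon\to0$ proves \eqref{eq:converse2}.
\end{proof}

\subsection{Lower bounds from Bell states}

We say that a channel $\Psi$ \emph{yields $m$ ebits} if, for some pure state $\varphi$ on $RA$, the state $(\id\otimes\Psi)(\varphi)$ can be turned into $m$ ebits by local operations and a classical message from Bob to Alice.

\begin{lemma}\label{lem:bell}
Every scrambling channel \eqref{eq:channel} yields $m$ ebits.
\end{lemma}

\begin{proof}
Alice sends one half of $|b_d\rangle$ and keeps the other half $R$. Bob returns the label $U$, and Alice applies the complex conjugate $\bar U$ to $R$. Since
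\[
(\bar U\otimes U)|b_d\rangle=|b_d\rangle=|b_k\rangle\otimes|b_r\rangle,
\]
the first $m$ qubits of $R$ and Bob's system $C$ are now in the state $|b_k\rangle$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\Psi$ be a channel of input dimension at most $2^n$ which yields $m\ge1$ ebits.
\begin{enumerate}[label=\rm(\arabic*)]
\item We have $\Cea(\Psi)\ge2m$ and $\Cfb(\Psi)\ge2m^2/(n+m)$.
\item Every channel $\Omega$ of input dimension at most $2^m$ satisfies $\Cfb(\Psi\otimes\Omega)\ge\Cea(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For the input $\varphi$ which yields the ebits, we have $S(R)\le n$, and $I(R:B)\ge2m$ by \ref{F2}. This proves the bound on $\Cea$. Now fix $\gamma>0$. The parties first use the channel $\lceil L(n+\gamma)/m\rceil$ times to create ebits. By \ref{F1}, they can then send $L(2m-\gamma)$ bits with $L$ further uses. As $L\to\infty$ and $\gamma\to0$, the rate tends to $2m/(1+n/m)$.

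(2) An optimal input for $\Cea(\Omega)$ has $S(R)\le m$. Divide the time into $N+1$ blocks, each consisting of $\lceil L(m+\gamma)/m\rceil$ uses of $\Psi\otimes\Omega$. In each block, $\Psi$ produces at least $L(m+\gamma)$ ebits. In the next block these are spent, according to \ref{F1}, to send $L(\Cea(\Omega)-\gamma)$ bits through $\Omega$. For fixed $N$ and $\gamma$, the total error tends to zero as $L\to\infty$, and the rate tends to
\[
\frac{N}{N+1}\cdot\frac{m}{m+\gamma}\,\big(\Cea(\Omega)-\gamma\big).
\]
Let $N\to\infty$ and $\gamma\to0$.
\end{proof}

\subsection{The asymptotic formula}

The two bounds meet for the Clifford group.

\begin{theorem}[Feedback capacity]\label{thm:capacity}
For all $n\ge64$ and $1\le m\le n$,
\[
\frac{2m^2}{n+m}\le\Cfb(\Phi_{n,m})\le\Big(1+\frac{10\log n}{n}\Big)\frac{2m^2}{n+m}.
\]
In particular, $\Cfb(\Phi_{n,m})\le4m^2/n$.
\end{theorem}

\begin{proof}
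The lower bound follows from Lemma \ref{lem:bell} and Proposition \ref{prop:lower}. For the upper bound put $Q=2m^2/(n+m)$. Note that $Q\ge m/n$, and that $6\le\log n\le n/10$ for $n\ge64$.

Suppose first that $n-m\ge5\log n$, and take $(\alpha,\eta)$ from Corollary \ref{cor:clifford}. Since $(1-x)^{-1}\le1+2x$ for $0\le x\le1/2$, we have
\[
\alpha m\le\frac{Q}{1-3\log n/n}\le\Big(1+\frac{6\log n}n\Big)Q,
\qquad
\eta\le\frac8n\,Q\le\frac{2\log n}{n}\,Q .
\]
The claim follows from \eqref{eq:converse1}.

Suppose next that $n-m<5\log n$, so that $m\ge n/2$. Applying \eqref{eq:converse1} to the admissible pair $(1,0)$ gives
\[
\Cfb(\Phi_{n,m})\le m=\Big(1+\frac{n-m}{2m}\Big)Q\le\Big(1+\frac{5\log n}n\Big)Q .
\]
The last assertion of the theorem holds because $10\log n\le n$.
\end{proof}

\begin{remark}\label{rem:three}
Let $m/n\to x\in(0,1)$. Then $\Cfb(\Phi_{n,m})/n\to2x^2/(1+x)$. This lies strictly between the two outer quantities in \eqref{eq:chain}. Indeed, $\Cea(\Phi_{n,m})\ge2m$ by Proposition \ref{prop:lower}, whereas $\limsup C(\Phi_{n,m})/n\le(2x-1)_+$ by Appendix \ref{app:unassisted}.
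\end{remark}

\section{Violation of additivity}\label{sec:violation}

\subsection{Raising a channel to its entanglement-assisted capacity}

We can now answer the question \eqref{eq:question}.

\begin{theorem}[Violation of additivity]\label{thm:violation}
Let $\Omega$ be any channel, and fix $m\ge1$ such that its input dimension is at most $2^m$. Then $\Cfb(\Phi_{n,m}\otimes\Omega)\ge\Cea(\Omega)$ for all $n\ge m$, and
\[
\lim_{n\to\infty}\Big[\Cfb(\Phi_{n,m}\otimes\Omega)-\Cfb(\Phi_{n,m})-\Cfb(\Omega)\Big]=\Cea(\Omega)-\Cfb(\Omega).
\]
In particular, if $\Cfb(\Omega)<\Cea(\Omega)$, then \eqref{eq:question} fails for $\Phi=\Phi_{n,m}$ and all large $n$.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{lem:bell} and Proposition \ref{prop:lower}(2). For fixed $m$ and large $n$, Corollary \ref{cor:clifford} applies, and its constants $\alpha$ and $\eta$ tend to zero. Theorem \ref{thm:converse} then gives both limits in \eqref{eq:intro-activation}, and the claim follows.
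\end{proof}

\begin{example}\label{ex:identity}
The noiseless channel $\id_m$ on $m$ qubits has $\Cfb(\id_m)=m$ \cite{DQSW} and $\Cea(\id_m)=2m$. For $m=1$ and $n\ge64$ we get
\[
\Cfb(\Phi_{n,1}\otimes\id_1)\ge2>1+\frac4n\ge\Cfb(\Phi_{n,1})+\Cfb(\id_1).
\]
The joint code is simply superdense coding with the ebits of Lemma \ref{lem:bell}.
\end{example}

The second channel can also be chosen to have almost no capacity.

\begin{theorem}[Unbounded violation]\label{thm:two-small}
Let $\ell\ge1$ be an integer and $0<\epsilon<1$. Put $m=\lceil64\ell^2/\epsilon\rceil$ and $n=\lceil4m^2/\epsilon\rceil$. Then $\Phi=\Phi_{n,m}$ and $\Omega=\Phi_{m,\ell}$ satisfy
\[
\Cfb(\Phi)\le\epsilon,\qquad\Cfb(\Omega)\le\epsilon,\qquad\Cfb(\Phi\otimes\Omega)\ge2\ell .
\]
Moreover, there is a channel $\Lambda$ with purely classical output such that $\Cfb(\Lambda)\le\epsilon$ and $\Cfb(\Phi\otimes\Lambda)\ge\ell$.
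\end{theorem}

\begin{proof}
The two upper bounds follow from Theorem \ref{thm:capacity}. The channel $\Omega$ has $m$ input qubits, and $\Cea(\Omega)\ge2\ell$ by Lemma \ref{lem:bell} and Proposition \ref{prop:lower}(1). So Theorem \ref{thm:violation} gives the lower bound.

Let $\Lambda$ be $\Omega$ followed by a measurement of the $\ell$ output qubits in the standard basis. Bob could perform this measurement himself, so $\Cfb(\Lambda)\le\Cfb(\Omega)$. On the Bell state input, and for each value of the label, the outcome is uniform over $2^\ell$ values and the corresponding states of $R$ are mutually orthogonal. Hence $\Cea(\Lambda)\ge\ell$, and Theorem \ref{thm:violation} applies again.
\end{proof}

\begin{remark}
The channel $\Lambda$ is entanglement-breaking. Feedback does not increase its own capacity \cite{BN}, and without feedback it is additive with every channel \cite{Shor}. Theorem \ref{thm:two-small} shows that these two properties do not combine. It also shows that no upper bound on $\Cfb$ which is subadditive under tensor products can be small on both $\Phi$ and $\Omega$.
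\end{remark}

\begin{corollary}
The feedback capacity is not a convex function of the channel. More precisely, for all $\ell$ and $\epsilon$ as above, there are two channels of feedback capacity at most $\epsilon$ whose equal mixture has feedback capacity at least $\ell/3$.
\end{corollary}

\begin{proof}
Take $\Phi$ and $\Omega$ from Theorem \ref{thm:two-small}. Let $\Phi'=\Phi\otimes\Tr$ and $\Omega'=\Tr\otimes\,\Omega$ act on the joint input system, with their outputs placed in orthogonal subspaces. These have the same feedback capacities as $\Phi$ and $\Omega$.

Consider the mixture $(\Phi'+\Omega')/2$. A Bell state input on the first factor gives $m$ ebits with probability $1/2$, and the feedback tells Alice when this has happened. A Bell state input on the second factor has $S(R)=m$ and mutual information at least $\ell$. Devote two thirds of the uses to the first kind of input and one third to the code in \ref{F1}. By the law of large numbers, every rate below $\ell/3$ is achieved.
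\end{proof}

\subsection{Shortening the label}

The name of a Clifford unitary takes of order $n^2$ bits, so the output of $\Phi_{n,m}$ is much larger than the violation it produces. Theorem \ref{thm:gain-loss} needs far less randomness, at the price of a constant factor.

\begin{theorem}[Extensive violation]\label{thm:short}
For $m\ge1$ and $n\ge\max\{8m,64\}$ there is an explicit scrambling channel $\Psi_{n,m}$ whose label takes at most $4\cdot16^mn^5$ values and which satisfies $\Cfb(\Psi_{n,m})\le14m^2/n$. Consequently, for $m\ge4$ the channel $\Psi=\Psi_{m^3,m}$ has output dimension $2^{5m+O(\log m)}$ at most, and
\[
\Cfb(\Psi)\le\frac{14}m,\qquad
\Cfb(\Psi\otimes\id_m)-\Cfb(\Psi)-\Cfb(\id_m)\ge m-\frac{14}m .
\]
\end{theorem}

\begin{proof}
First, we choose $V$. In dimension $d=2^n$ there are $d+1$ explicit mutually unbiased bases \cite{WF}, meaning that vectors from different bases have inner products of modulus $d^{-1/2}$. Take $n$ of them, let $V_y$ map the $y$-th one to the standard basis, and let $V$ be uniform over $V_1,\dots,V_n$.

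Put $q=2^{-n/4}$ and fix a state $\rho$ on $A$. For each $y$, at most $1/q$ indices $i$ have $p_i>q$. The sum of these $p_i$ equals $\Tr[\rho\,\Pi_y]$, where $\Pi_y$ projects onto the span of at most $k/q$ vectors of the $y$-th basis. Bounding the operator norm by the Hilbert--Schmidt norm gives $\|\Pi_y\Pi_{y'}\|\le k/(q\sqrt d)$ for $y\ne y'$. The matrix $\sum_y\Pi_y$ has the same norm as the block matrix $(\Pi_y\Pi_{y'})_{y,y'}$, which is at most $1+nk/(q\sqrt d)$. Therefore
\[
\E\sum_{i:\,p_i>q}p_i\le\frac1n+2^{m-n/4}\le\frac1n+2^{-n/8}\le\frac2n .
\]

Second, we choose $h$ by the polynomial construction of \cite{AGHP}. Let $\F$ be the field with $2^b$ elements, where $b=2m+\lceil2\log n\rceil$, and fix a surjective $\F_2$-linear map $\pi\colon\F\to\F_2^{2m}$. Read $i\in\F_2^{n-m}$ as the coefficient list of a polynomial $f_i$ of degree less than $n$. For independent uniform $x,z\in\F$, set
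\[
h(i)=\pi\big(zf_i(x)\big).
\]
If $i\ne j$, then $f_i+f_j$ has fewer than $n$ roots. When $x$ is not one of them, $h(i)+h(j)$ is uniform. Each value is thus taken with probability at most $k^{-2}+n2^{-b}\le(1+1/n)k^{-2}$, so $h$ is $(1/n)$-universal.

Now let $\Psi_{n,m}$ be the channel \eqref{eq:channel} for $U=G_hV$. This unitary takes at most $n2^{2b}\le4\cdot16^mn^5$ values, and it gives the same probabilities $p_i$ as $V$. Theorem \ref{thm:gain-loss} with $\delta=1/n$ and $\theta=2/n$ provides an admissible pair with
\[
\alpha=\frac{2m}{2m+n/4-\log e}\le\frac{8m}n,
\qquad
\eta\le\frac{\log e}n+4\cdot2^{-n/4}+\frac{4m}n\le\frac{6m}n .
\]
By \eqref{eq:converse1}, we get $\Cfb(\Psi_{n,m})\le14m^2/n$.

Finally, Lemma \ref{lem:bell} and Proposition \ref{prop:lower}(2) give $\Cfb(\Psi_{n,m}\otimes\id_m)\ge2m$, while $\Cfb(\id_m)=m$. Taking $n=m^3$ proves the remaining claims.
\end{proof}

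\begin{remark}
The feedback capacity never exceeds the logarithm of the output dimension \cite{DQSW}. For $\Psi\otimes\id_m$ this logarithm is at most $6m+O(\log m)$. The violation in Theorem \ref{thm:short} is therefore of the largest possible order in terms of the output size.
\end{remark}

\section{Discussions}\label{sec:discussions}

Theorem \ref{thm:capacity} shows that a two-stage code is asymptotically optimal for $\Phi_{n,m}$: first collect ebits, then spend them. We do not know whether $\Cfb(\Phi_{n,m})$ equals $2m^2/(n+m)$ exactly when $m<n$. Our upper bound is also a weak converse, and it says nothing about how fast the success probability decays above the capacity.

By Theorem \ref{thm:violation}, a channel $\Omega$ can satisfy \eqref{eq:question} for every $\Phi$ only if $\Cfb(\Omega)=\Cea(\Omega)$. It would be interesting to know whether this condition is also sufficient. Finally, our joint codes rely on feedback to undo the random unitary, so the results above do not address the additivity of the unassisted capacity $C$.

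\appendix

\section{A scalar model for two matrices}\label{app:scalar}

Frenkel's formula \cite[Theorem 6]{Frenkel} states that positive semi-definite matrices $\tau$ and $\omega$ of the same size satisfy
\begin{equation}\label{eq:frenkel}
(\ln2)\,D(\tau\|\omega)=\Tr(\tau-\omega)+\int_{-\infty}^\infty\frac{\Tr\big((1-t)\tau+t\omega\big)_-}{|t|\,(t-1)^2}\,dt .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:scalar}]
The function $F(s)=\Tr(\tau-s\sigma)_+$ is convex on $\R$. It equals $\Tr\tau-s$ for $s\le0$ and vanishes for $s\ge K$. Its distributional second derivative is therefore a probability measure $\nu$ on $[0,K]$, and
\[
F(s)=\int(u-s)_+\,d\nu(u),\qquad s\in\R .
\]
Setting $s=0$ gives $\int u\,d\nu(u)=\Tr\tau$.

We claim that for all real $x$ and $y$,
\begin{equation}\label{eq:pencil}
\Tr(x\tau+y\sigma)_\pm=\int(xu+y)_\pm\,d\nu(u).
\end{equation}
For $x>0$ and the positive part, this is the formula for $F$ after scaling. The negative part follows by subtracting the identity $\Tr(x\tau+y\sigma)=\int(xu+y)\,d\nu(u)$. The case $x<0$ follows by changing the signs of $x$ and $y$, and the case $x=0$ is immediate.

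Now apply \eqref{eq:frenkel} with $\omega=a\sigma+b\tau$. Every matrix on its right-hand side is a real linear combination of $\tau$ and $\sigma$. By \eqref{eq:pencil} and Tonelli's theorem, that right-hand side is the $\nu$-integral of the same expression for the $1\times1$ matrices $u$ and $a+bu$. By \eqref{eq:frenkel} again, the latter expression equals $u\ln(u/(a+bu))$.
\end{proof}

\section{The capacity without feedback}\label{app:unassisted}

The following bound is used only in Remark \ref{rem:three}. Its proof is the average purity argument which Smith and Smolin \cite{SS} applied to their channels.

\begin{proposition}
We have $C(\Phi_{n,m})\le\log(1+2^{2m-n})$.
\end{proposition}

\begin{proof}
Let $F_A$ and $F_C$ be the operators which swap two copies of $A$ and of $C$, respectively. The $2$-design property gives
\[
\E\big[(U^*)^{\otimes2}(F_C\otimes I)\,U^{\otimes2}\big]=aI+bF_A,
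\qquad a=\frac{r(k^2-1)}{d^2-1},\quad b=\frac{k(r^2-1)}{d^2-1}.
\]
This matrix has norm $a+b=(k+r)/(d+1)$. Hence, for any input to $L$ uses of the channel, the state of $C^{\otimes L}$ has average purity at most $(a+b)^L$, the average being taken over the labels. By the inequality $S(\omega)\ge-\log\Tr\omega^2$ and Jensen's inequality, its average entropy is at least $-L\log(a+b)$. The labels are independent of the input, so the Holevo information of $\Phi_{n,m}^{\otimes L}$ is at most
\[
L\log\frac{k(k+r)}{d+1}\le L\log\Big(1+\frac{k^2}{d}\Big).
\]
Holevo's bound and Fano's inequality give the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHP}
N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta,
Simple constructions of almost $k$-wise independent random variables,
\emph{Random Structures Algorithms} 3 (1992), 289--304.

\bibitem{BDSS}
C.~H.~Bennett, I.~Devetak, P.~W.~Shor and J.~A.~Smolin,
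Inequalities and separations among assisted capacities of quantum channels,
\emph{Phys. Rev. Lett.} 96 (2006), 150502.

\bibitem{BSST}
C.~H.~Bennett, P.~W.~Shor, J.~A.~Smolin and A.~V.~Thapliyal,
Entanglement-assisted capacity of a quantum channel and the reverse Shannon theorem,
\emph{IEEE Trans. Inform. Theory} 48 (2002), 2637--2655.

\bibitem{BCY}
M.~Berta, H.-C.~Cheng and Y.~Yao,
Tight any-shot quantum decoupling,
arXiv:2602.17430.

\bibitem{Bowen}
G.~Bowen,
Quantum feedback channels,
\emph{IEEE Trans. Inform. Theory} 50 (2004), 2429--2434.

\bibitem{BN}
G.~Bowen and R.~Nagarajan,
On feedback and the classical capacity of a noisy quantum channel,
\emph{IEEE Trans. Inform. Theory} 51 (2005), 320--324.

\bibitem{CGHHL}
H.-C.~Cheng, L.~Gao, C.~Hirche, H.-W.~Huang and P.-C.~Liu,
Sharp estimates of quantum covering problems via a novel trace inequality,
arXiv:2507.07961.

\bibitem{CW}
M.~Christandl and A.~Winter,
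``Squashed entanglement'': an additive entanglement measure,
\emph{J. Math. Phys.} 45 (2004), 829--840.

\bibitem{DHW}
I.~Devetak, A.~W.~Harrow and A.~Winter,
A resource framework for quantum Shannon theory,
\emph{IEEE Trans. Inform. Theory} 54 (2008), 4587--4618.

\bibitem{DKQSWW}
D.~Ding, S.~Khatri, Y.~Quek, P.~W.~Shor, X.~Wang and M.~M.~Wilde,
Bounding the forward classical capacity of bipartite quantum channels,
\emph{IEEE Trans. Inform. Theory} 69 (2023), 3034--3061.

\bibitem{DQSW}
D.~Ding, Y.~Quek, P.~W.~Shor and M.~M.~Wilde,
Entropy bound for the classical capacity of a quantum channel assisted by classical feedback,
\emph{Proc. IEEE Int. Symp. Inform. Theory} (2019); arXiv:1902.02490.

\bibitem{DLT}
D.~P.~DiVincenzo, D.~W.~Leung and B.~M.~Terhal,
Quantum data hiding,
\emph{IEEE Trans. Inform. Theory} 48 (2002), 580--598.

\bibitem{Frenkel}
P.~E.~Frenkel,
Integral formula for quantum relative entropy implies data processing inequality,
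\emph{Quantum} 7 (2023), 1102.

\bibitem{Hastings}
M.~B.~Hastings,
Superadditivity of communication capacity using entangled inputs,
\emph{Nature Physics} 5 (2009), 255--257.

\bibitem{HP}
P.~Hayden and J.~Preskill,
Black holes as mirrors: quantum information in random subsystems,
\emph{J. High Energy Phys.} 09 (2007), 120.

\bibitem{HW}
P.~Hayden and A.~Winter,
Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$,
\emph{Comm. Math. Phys.} 284 (2008), 263--280.

\bibitem{HT}
C.~Hirche and M.~Tomamichel,
Quantum R\'enyi and $f$-divergences from integral representations,
\emph{Comm. Math. Phys.} 405 (2024), 208.

\bibitem{LWZG}
K.~Li, A.~Winter, X.~Zou and G.~Guo,
Private capacity of quantum channels is not additive,
\emph{Phys. Rev. Lett.} 103 (2009), 120501.

\bibitem{LHC}
P.-C.~Liu, C.~Hirche and H.-C.~Cheng,
Layer cake representations for quantum divergences,
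arXiv:2507.07065.

\bibitem{Shannon}
C.~E.~Shannon,
The zero error capacity of a noisy channel,
\emph{IRE Trans. Inform. Theory} 2 (1956), 8--19.

\bibitem{Shor}
P.~W.~Shor,
Additivity of the classical capacity of entanglement-breaking quantum channels,
\emph{J. Math. Phys.} 43 (2002), 4334--4340.

\bibitem{SS}
G.~Smith and J.~A.~Smolin,
Extensive nonadditivity of privacy,
\emph{Phys. Rev. Lett.} 103 (2009), 120503.

\bibitem{SY}
G.~Smith and J.~Yard,
Quantum communication with zero-capacity channels,
\emph{Science} 321 (2008), 1812--1815.

\bibitem{Wang}
J.~Wang,
Unbounded Holevo additivity gaps in finite dimensions,
arXiv:2609.18222.

\bibitem{Wilde}
M.~M.~Wilde,
Entanglement-of-formation potentials for feedback-assisted classical communication and randomness distillation,
arXiv:2610.04831.

\bibitem{WF}
W.~K.~Wootters and B.~D.~Fields,
Optimal state-determination by mutually unbiased measurements,
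\emph{Ann. Physics} 191 (1989), 363--381.

\end{thebibliography}

\end{document}
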